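\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{question}{Question}

\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Fitt}{\mathrm{Fitt}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Murphy's law for reduced Hilbert schemes of points on threefolds]{Murphy's law for reduced Hilbert schemes of points on threefolds}
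\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Hilb^d(\AA^3)_{\red}$ be the variety underlying the Hilbert scheme of $d$ points in complex affine three-space. We prove that every reduced singularity defined over $\mathbb{Q}$ occurs, up to a smooth factor, on $\Hilb^d(\AA^3)_{\red}$ for some $d$. No retraction is needed. The same holds for Quot schemes of points on smooth threefolds and for varieties of commuting triples of matrices. The main tool is a class of modules on space curves whose deformations over reduced bases are all equimultiple.
\end{abstract}

\maketitle

\section*{Introduction}

The geometry of the Hilbert scheme $\Hilb^d(\AA^n)$ of subschemes of length $d$ depends drastically on $n$. For $n=2$, it is smooth and irreducible \cite{Fogarty}. For large $n$, one expects Murphy's law in the sense of Vakil \cite{Vakil}: every singularity should occur, up to a smooth factor. After work of Erman on Hilbert function strata \cite{Erman}, Jelisiejew proved this up to retraction for $n\geq 16$ \cite{Jelisiejew}. Irrational components exist for $n\geq12$ \cite{FPS}.

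Threefolds sit between these extremes. The scheme $\Hilb^d(\AA^3)$ is a critical locus \cite{BBS}, and its tangent spaces have dimension congruent to $d$ modulo $2$ at monomial ideals \cite{MNOP}. Ramkumar and Sammartano extended this parity to homogeneous ideals \cite{RS}, and pointed to these features as signs that the space might be well behaved. Parity fails in general \cite{GGGL}, and the Behrend function is not constant \cite{JKS}. Beyond this, little is known about which singularities occur. The scheme is reducible for $d\geq78$ \cite{Iarrobino}, but describing a second component is an open problem in \cite[Problem VII]{Problems}; see \cite{Sivic} for a recent account.

\begin{question}
Does the special structure of $\Hilb^d(\AA^3)$ place any restriction on the singularities of its underlying variety?
\end{question}

We show that it does not.

\begin{thm}\label{Main}
Let $X$ be a reduced scheme of finite type over $\mathbb{Q}$, and let $\mathsf{x}\in X(\C)$. There exist integers $d,m,n$ and a point $Z\in\Hilb^d(\AA^3_\C)$ such that
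$$
\widehat{\OO}_{\Hilb^d(\AA^3)_{\red},\,Z}[[t_1,\dots,t_m]]\cong\widehat{\OO}_{X_\C,\,\mathsf{x}}[[s_1,\dots,s_n]].
$$
\end{thm}

The Hilbert scheme is defined over $\mathbb{Q}$, so the theorem determines exactly which singularity types occur on its reduction. For instance, there are components with cusps in codimension one, components with normal points that are not Cohen--Macaulay, and points with exactly two branches, which are smooth and meet in any prescribed codimension.

As in \cite{Jelisiejew}, we surround a given singularity with a general frame that prevents deformations of negative degree. The frames of \cite{Jelisiejew} have trivial negative tangents. In three variables, large tangent spaces stand in the way of that method \cite{Sivic}, and we must rule out negative deformations by a nonlinear argument. We place $Z$ on a complete intersection curve $\Sigma$ and study the module $F=I_Z/I_\Sigma$. For suitable $F$, Theorem \ref{Equimultiple} shows that all deformations of $(\Sigma,F)$ over reduced bases are equimultiple. Its proof has two halves: a count of lattices shows that a negative deformation must have small rank, and an inequality for sheaves on $\PP^2$ shows that a tangent vector of small rank vanishes. We apply this theorem at the origin, and again at finitely many points of the blowup. The positions of these points are constrained by a line arrangement, and we conclude by Mn\"ev--Sturmfels universality \cite{LV}, as in \cite{Vakil}.

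\section*{Proof of the main result}

We work over $\C$. Let $S=\C[x,y,z]$, $\PP^2=\mathrm{Proj}\,S$, $\xi=x/z$ and $\eta=y/z$. Deformations are flat, over complete noetherian local $\C$-algebras $R$ with residue field $\C$.

The entries of a map of graded free modules have prescribed degrees. A matrix of the same format over $R[[x,y,z]]$ is \textbf{admissible} if no entry has a term below the prescribed degree. Its \textbf{leading part} consists of the terms of the prescribed degree. A \textbf{lift} of a homogeneous matrix is a polynomial matrix obtained by adding terms of lower degree.

\begin{notation}[Frames]\label{Frames}
Let $\Gamma_0\subseteq\PP^2\setminus V(z)$ be either empty, or a complete intersection $V(f,g)$ of degrees $k,b$, where $f$ is reduced and every component of $V(f)$ contains more than $k^2$ distinct points of $\Gamma_0$. Put $D_0=\deg\Gamma_0$, and fix an integer $\delta_1\geq0$. \emph{All constants in $O(\cdot)$ depend only on $\Gamma_0$ and $\delta_1$.}

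Let $K$ be any integer that is large in terms of these constants, and let $\eps=K^{-1/2}$. Choose $N\geq K^2$ and integers $N_1,\dots,N_K$ with
$$
N_{j+1}\geq N_j+3,\qquad N\leq N_1\leq N_{K-2}\leq2N,\qquad \sqrt K N\leq N_{K-1}<N_K\leq2\sqrt KN,
$$
such that $D=D_0+\sum N_j$ equals $4a$ for an integer $a$. Then $N_{K-1}$ and $N_K$ are comparable to $\eps a$, and $\sum N_j^2+KD=O(\eps^2a^2)$.

Given pairwise non-proportional linear forms $\lambda_j(x,y)$, let $\ell_j=\lambda_j+c_jz$ with general $c_j$, and let $\Gamma_j$ consist of $N_j$ general points of the line $\ell_j$. We call $\Gamma=\Gamma_0\cup\dots\cup\Gamma_K$ a \textbf{frame}.
\end{notation}

A frame is built by basic double links. If $I_j$ is the ideal of $\Gamma_0\cup\dots\cup\Gamma_j$, then $N_j$ exceeds the regularity of $I_{j-1}$, and $I_j=\ell_jI_{j-1}+(g_j)$ with $g_j\in I_{j-1}$ of degree $N_j$. This describes the Hilbert--Burch matrix $\Phi$ of $\Gamma$. Start with the row $(g,-f)$, numbered $0$; if $\Gamma_0$ is empty, start instead with an empty column, numbered $0$. For $j=1,\dots,K$, add a row and a column, of degrees $N_j+K-j+1$ and $N_j+K-j$, which meet in the entry $\ell_j$. All entries above $\ell_j$ have prescribed degree at most $-2$.

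\begin{lemma}[Lifts of the cone]\label{Lifts}
Let $\wt\Sigma\subseteq\AA^3$ be defined by the maximal minors of a lift $\wt\Phi$. Then $\wt\Sigma=C_0\cup\dots\cup C_K$, where $C_j$ meets the plane at infinity in $\Gamma_j$, and $C_j$ is a reduced plane curve for $j\geq1$. If $\wt\Sigma$ has the same support as the cone over $\Gamma$, then it equals that cone.
\end{lemma}

\begin{proof}
The matrix $\wt\Phi$ is still block triangular. Hence $C_0=V(\wt f,\wt g)$ and $C_j=V(\wt\ell_j,\wt g_j)$, for lifts of these forms. Suppose the support is the cone. Every homogeneous part of $\wt f$ vanishes at the points of $\Gamma_0$, so $\wt f=f$ by B\'ezout's theorem. On a general line through the origin in any component of $V(f)$, the polynomial $\wt g$ vanishes only at the origin, so it equals $g$. Thus $\wt g\equiv g\pmod f$. The two curves are Cohen--Macaulay and agree generically, so they are equal.
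\end{proof}

Let $W$ be an $\OO_\Gamma$-module with the same length as $\OO_\Gamma$ at each point. The variables $x,y,z$ act on $W$ and $W^*$ as $\xi,\eta,1$. For a subspace $A\subseteq W$ of dimension $a$, put
$$
B=S_1A\subseteq W,\qquad A'=B^\perp\subseteq W^*,\qquad B'=S_1A',\qquad G=\bigoplus_{i\geq0}S_iA.
$$

\begin{lemma}[General generators]\label{Generators}
Let $A$ be general.
\begin{enumerate}
\item We have $B\cong A\otimes S_1$ and $B'\cong A'\otimes S_1$, and $A'$ is a general $a$-dimensional subspace of $W^*$.
\item The module $G$ has Hilbert function $(a,3a,4a,4a,\dots)$ and resolution
$$0\to S(-4)^a\xrightarrow{\,Q\,}S(-2)^{2a}\xrightarrow{\,P\,}A\otimes S\to G\to0.$$
Up to a shift, the dual complex resolves $G'=\bigoplus S_iA'$.
\item For every $4$-dimensional $\Omega\subseteq S_2$, the kernel of $A\otimes\Omega\to W$ has dimension $O(\eps a)$.
\end{enumerate}
\end{lemma}

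\begin{proof}
The two isomorphisms in (1) and the bound in (3) are open conditions on $(W,A)$, so it suffices to find an example with $W$ semisimple. Each $\Gamma_j$ has degree at most $a$. We can therefore divide the points, counted with multiplicity, into $a$ quadruples, each meeting four different $\Gamma_j$. No quadruple contains three collinear points. Let $A$ be spanned by their indicator vectors. The two isomorphisms hold for each quadruple.

Call a quadruple bad if a nonzero element of $\Omega$ vanishes on it. For fixed $\Omega$, this is a proper closed condition. Nine quadruples that avoid $\Gamma_0$ and use $36$ different lines are jointly general. Since $\dim\mathrm{Gr}(4,6)=8$, they cannot all be bad for the same $\Omega$. So at most $32N_K+D_0$ quadruples are bad, which gives (3).

Comparing dimensions gives $B'=A^\perp$. Thus $A\mapsto A'$ is generically injective, hence dominant. If $e'$ annihilates $S_1B$, then $S_1e'\subseteq A'$, and the relation $x(ze')=z(xe')$ forces $e'=0$. So $S_2A=W$, and likewise $S_2A'=W^*$. By local duality, $\Ext^2_S(G,S)=G'(4)$. Both $G$ and $G'$ are generated in degree $0$ and have no linear relations, which gives (2).
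\end{proof}

We fix a general $A$. Our first goal is to show that $G$ has no nonzero negative tangent vector of small rank.

\begin{lemma}[Few relations]\label{Relations}
Let $U_1\subseteq U\subseteq B$ with $\dim U\leq3r\leq3a$. Let $\Theta$ be a matrix of linear forms, of generic rank $r$, whose columns lie in the kernel of $U\otimes S_1\to W$. Put $r_1=\dim(U_1\cap\mathrm{im}\,\Theta(\theta))$ for general $\theta\in\PP^2$. Then
$$4r_1\leq3\dim U_1+O(\eps r+r^2/a).$$
The same holds for subspaces of $B'$.
\end{lemma}

\begin{proof}
Put $u=\dim U_1$. We may keep only $r$ columns of $\Theta$. Then $\Theta$ and the position of $U_1$ in an abstract copy of $U$ depend on $O(r^2)$ parameters; fix them.

At $\theta\in\Gamma\setminus\Gamma_0$, the $\theta$-coordinate of $U_1\to W$ vanishes on $U_1\cap\mathrm{im}\,\Theta(\theta)$. This space has dimension at least $r_1-(r-\mathrm{rk}\,\Theta(\theta))$. The drop in rank is at most the multiplicity at $\theta$ of a nonzero $r\times r$ minor. Factoring the $\ell_j$ out of that minor shows that these multiplicities add up to at most $r(N_K+K)$. Hence the subspaces $U_1\subseteq W$ admitting such data form a family of dimension at most $4a(u-r_1)+O(\eps ra+r^2)$.

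The condition $U_1\subseteq(A')^\perp=B$ has codimension $ua$ in the Grassmannian of the $A'$. As $A'$ is general, $ua$ is at most the dimension of this family. The proof for $B'=A^\perp$ is identical.
\end{proof}

We call a polynomial matrix \textbf{small} if all its coefficient matrices have rank $O(\eps a)$.

\begin{lemma}[No small tangents]\label{Small}
If $P_1,Q_1$ are matrices of linear forms with $P_1Q+PQ_1=0$ and $P_1$ is small, then $P_1=0$ and $Q_1=0$.
\end{lemma}

\begin{proof}
The columns of $P$ have no linear syzygies. So every constant vector killed by $P_1Q$ is killed by $Q_1$. It follows that $Q_1$ is small, and that it suffices to prove $P_1=0$. Suppose $P_1\neq0$, and consider the exact sequence
$$0\to\textstyle\bigwedge^3S_1\to S_1^{\otimes3}\to(S_1\otimes S_2)\oplus(S_2\otimes S_1)\to S_3\to0.$$
Tensor it with $A$ and $A'$. The two factorizations $P_1\cdot Q$ and $-P\cdot Q_1$ are then the partial symmetrizations of a tensor
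$$\Theta\in A\otimes S_1^{\otimes3}\otimes A'=B\otimes S_1\otimes B'.$$
This is a matrix of linear forms whose columns are relations on $B$ and whose rows are relations on $B'$. It is nonzero and unique modulo $A\otimes\bigwedge^3S_1\otimes A'$. Since $P_1$ and $Q_1$ are small, one choice involves only subspaces of $A$ and $A'$ of dimension $O(\eps a)$. Choose $\Theta$ of minimal generic rank $r$. Then $0<r=O(\eps a)$.

Let $\cR\subseteq B\otimes\OO(1)$ and $\cR'\subseteq B'\otimes\OO(1)$ be the sheaves on $\PP^2$ generated by the columns and by the rows. Their sections are relations, and $\Theta$ induces a generically perfect pairing $\cR\times\cR'\to\OO(1)$. Therefore $c_1(\cR)+c_1(\cR')\leq r$. Put $h=h^0(\cR)$ and $h'=h^0(\cR')$. Both are at most $3r$, since both sheaves embed in $\OO(1)^r$.

For $0\ne e\in A$, the three Koszul relations on $xe,ye,ze$ generate a sheaf $\cT_e\cong T_{\PP^2}(-1)$. The vectors $e$ with $\cT_e\subseteq\cR$ form a space, say of dimension $m$, and give a subsheaf $\cT\cong T_{\PP^2}(-1)^m$ of $\cR$. Define $m'$ and $\cT'\subseteq\cR'$ likewise. We prove three inequalities.

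First, $\cT$ and $\cT'$ are orthogonal. Otherwise, the pairing on some $\cT_e\times\cT_{e'}$ is a nonzero multiple of the determinant. Generically, $\Theta$ is the inverse of the pairing, so it splits off the inverse of this restriction. That inverse lies in $e\otimes\bigwedge^3S_1\otimes e'$, and subtracting it lowers $r$ by $2$. Hence
\begin{equation}\label{I1}
2(m+m')\leq r.
\end{equation}

Second, take a tensor in the kernel of $H^0(\cR)\otimes S_1\to H^0(\cR(1))$. As an element of $A\otimes S_1^{\otimes3}$, it is skew in the last two factors. Symmetrizing the first two gives a linear syzygy of $P$, which must vanish. So the tensor is totally skew, and the kernel has dimension $m$. Restriction to a general line gives $h^0(\cR(1))\leq h+2r+c_1(\cR)$. Thus $m\geq2h-2r-c_1(\cR)$, and by symmetry
\begin{equation}\label{I2}
m+m'\geq2(h+h')-5r.
\end{equation}

Third, let $U\subseteq B$ be the smallest subspace with $\cR\subseteq U\otimes\OO(1)$. The rows of $\Theta$ embed $U^*$ in $H^0(\cR')$. Let $U_1\subseteq U$ be the annihilator of $U^*\cap H^0(\cT')$. Then $\dim U_1\leq h'-3m'$ and $r_1\geq r-2m'$. Lemma \ref{Relations} gives $m'\leq3h'-4r+O(\eps r)$, and by symmetry
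\begin{equation}\label{I3}
m+m'\leq3(h+h')-8r+O(\eps r).
\end{equation}

Together, \eqref{I2} and \eqref{I3} give $m+m'\geq r-O(\eps r)$. This contradicts \eqref{I1}.
\end{proof}

Next, we show that the negative deformations that concern us are small. Let $\wt P,\wt Q$ be lifts with $\wt P\wt Q=0$. Then $\wt G=\coker\wt P$ is free of rank $D$ over $\C[z]$. Suppose that $\wt G$ has the same support cycle as a curve $\wt\Sigma$ of Lemma \ref{Lifts}. Write
$$V=\wt G\otimes_{\C[z]}\C(z)=V_0\oplus\dots\oplus V_K,$$
with $V_j$ supported on $C_j$. A \textbf{lattice} in a sum of some of the $V_j$ is a finitely generated $S$-submodule that spans it.

\begin{lemma}[Extensions of lattices]\label{Extensions}
Let $i\in\{K-1,K\}$ and $n=D-N_i$. Fix lattices $\Lambda_j\subseteq V_j$ for $j\neq0,i$, and filter $\bigoplus_{j\neq0,i}V_j$ by partial sums. The lattices with successive quotients $\Lambda_j$ form a variety of dimension at most $n^2/4$.
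\end{lemma}

\begin{proof}
Let $X_j,Y_j$ be the matrices of $x,y$ on $\Lambda_j$ over $\C[z]$. For $j\neq l$, the determinant of the operator $u\mapsto X_ju-uX_l$ has degree $N_jN_l$, because $\xi$ takes different values on $\Gamma_j$ and $\Gamma_l$. Choose a complement to its image. Our lattices are $\gamma\cdot\bigoplus\Lambda_j$, with $\gamma$ block unipotent over $\C(z)$. There is a unique choice of $\gamma$ for which the off-diagonal blocks of $X=\gamma^{-1}(\bigoplus X_j)\gamma$ lie in these complements. The matrix $X$ determines $\gamma$, hence also $Y=\gamma^{-1}(\bigoplus Y_j)\gamma$.

Thus our variety is the closed set of those $X$ for which $Y$ is polynomial. Conjugation by block scalars contracts it to a point. So its dimension is upper semicontinuous in families of commuting pairs $(X_j,Y_j)$ that preserve the leading terms of the above determinants.

Filter $\Lambda_j$ by pole order at infinity. Rescaling $\AA^3$ degenerates each $\Lambda_j$ to its associated graded module. That module has a filtration whose quotients are the coordinate rings of the lines over $\Gamma_j$, so it degenerates to their direct sum. We may therefore assume $\bigoplus X_j=z\boldsymbol\xi$ and $\bigoplus Y_j=z\boldsymbol\eta$, where $\boldsymbol\xi,\boldsymbol\eta$ are the diagonal matrices of coordinates of the points. Take the constant matrices as complements. Then $X=z\boldsymbol\xi+[\boldsymbol\xi,w]$ with $w$ constant and strictly block upper triangular. Induction on the distance from the diagonal shows that $Y$ is polynomial exactly when
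$$\big[[\boldsymbol\xi,w],[\boldsymbol\eta,w]\big]=0,$$
and that then $Y=z\boldsymbol\eta+[\boldsymbol\eta,w]$.

These equations define a cone. Since the frame is general, we may bound its dimension after moving all points of $\Gamma_j$ to $(t_j,t_j^2)$, with the $t_j$ distinct. For $u=[\boldsymbol\xi,w]$, the $(j,l)$ block of the equation becomes $(t_l-t_j)(u^2)_{jl}=0$. Finally, a nilpotent conjugacy class meets the upper triangular matrices in half its dimension \cite{Spaltenstein}. Hence square-zero upper triangular matrices of size at most $n$ form a variety of dimension at most $\max_\rho\rho(n-\rho)\leq n^2/4$.
\end{proof}

For an ideal $J$ of finite colength on a smooth surface, let $c_q$ be the order of its weak transform at a proper or infinitely near point $q$. We use two classical facts. The proximity inequality says that $c_q\geq\sum c_{q'}$, summed over the points $q'$ proximate to $q$. Noether's formula says that $\sum_\gamma\ord_\gamma J=\sum_qc_qm_q$, where $\gamma$ runs over the branches of a reduced curve with multiplicities $m_q$. The next bound is in the spirit of the Hoskin--Deligne formula.

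\begin{lemma}\label{Fitting}
If $J=\Fitt_0(T)$ for a module $T$ of finite length, then $\sum_qc_q\leq\dim_\C T$.
\end{lemma}

\begin{proof}
We may assume that $T$ is supported at one point $p$, with general coordinates $u,v$. Its pullback to the chart $v=uw$ of the blowup is the cokernel $T'$ of $wu-v$ on $T[w]$. The rank of $T'$ over $\C[w]$ is the length of the restriction of $T$ to a general line, namely $c_p$. So the pencil $wu-v$ has rank $\dim T-c_p$, and the torsion submodule $T_1\subseteq T'$ has at most this length. The quotient $T'/T_1$ has a square presentation with determinant $u^{c_p}$. Hence $\Fitt_0(T')=u^{c_p}\Fitt_0(T_1)$, and we conclude by induction.
\end{proof}

\begin{lemma}[Rigidity of lifts]\label{Rigidity}
Suppose that $\wt G$ belongs to an irreducible family of lattices $h\wt G\subseteq\Lambda\subseteq h^{-1}\wt G$ of dimension at least $4a^2-O(\eps^2a^2)$, where $0\ne h\in\C[z]$ has degree $O(\eps^2a^2)$. Then $(\wt P,\wt Q)$ is a translate of $(P,Q)$.
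\end{lemma}

\begin{proof}
Let $i\in\{K-1,K\}$ and $n=D-N_i$, and let $\Pi=V(\wt\ell_i)$ be the plane of $C_i$.

\emph{Step 1: counting parameters.} Filter $V$ with $V_i$ first and $V_0$ last. Let $\Lambda_j$ be the successive quotients of $\Lambda$, and let $\Lambda'=\Lambda/\Lambda_i$.

For $j\geq1$, the lattice $\Lambda_j$ moves in a product of affine Springer fibers. The dimension of each is the local $\delta$-invariant of the plane curve $C_j$ \cite{Bezrukavnikov}, so $\Lambda_j$ has at most $N_j^2/2$ parameters. The lattice $\Lambda_0$ has at most $2D_0^2\deg h$ parameters, even as a $\C[z]$-module. The operator $u\mapsto Xu-uX'$ of Lemma \ref{Extensions} shows that gluing $\Lambda_0$ to the rest of $\Lambda'$ takes at most $D_0D$ parameters. By that lemma, the pair $(\Lambda_i,\Lambda')$ has at most $n^2/4+O(\eps^2a^2)$ parameters.

Given the pair, $\Lambda$ moves in a torsor under $\Hom_S(T,V_i/\Lambda_i)$, where $T=\Lambda'/\wt\ell_i\Lambda'$ has length $n$. So, for general $\Lambda$,
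$$\dim\Hom_S(T,V_i/\Lambda_i)\geq(D^2-n^2)/4-O(\eps^2a^2)\geq N_i\big(2a-O(\eps a)\big).$$
At each point of $\Pi$, keep as many general relations of $T$ as it has generators. The resulting square matrix shows that the left side is at most $\sum_\gamma\ord_\gamma\Fitt_0(T)$, summed over the branches of $C_i$. This sum is the length of the pullback of $T$ to the normalization of $C_i$, so it is upper semicontinuous.

Let $\Lambda$ tend to $\wt G$, and replace $T$ by its flat limit. Now $T$ is a quotient of $\wt G|_\Pi$ of length at most $4a$. Let $c_q$ be the orders of $\Fitt_0(T)$ and $m_q$ the multiplicities of $C_i$. We have
$$\sum c_qm_q\geq N_i\big(2a-O(\eps a)\big),\qquad\sum c_q\leq4a,\qquad\sum m_q(m_q-1)\leq N_i^2.$$
The Cauchy--Schwarz inequality for $c_q$ and $\max(m_q-1,0)$ gives
\begin{equation}\label{Squares}
\sum c_q^2\geq4a^2-O(\eps a^2).
\end{equation}

\emph{Step 2: finding a point.} Suppose that $s$ of the points $q$ lie on a line $L\subseteq\Pi$, and that they include their predecessors. We claim that their orders add up to at most $2a+s$. Indeed, $\Fitt_0(T)$ contains the maximal minors of $\wt P|_\Pi$, which have degree at most $2a$. Since $\Gamma_i$ is reduced, the leading form of some minor vanishes at most simply at the point at infinity of $L$. That minor contains $L$ at most once. Remove this factor and intersect with $L$ to obtain the claim.

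List the orders as $c_1\geq c_2\geq\cdots$, with predecessors first. The first two points are collinear, so $c_1+c_2\leq2a+2$. Also $\sum c_q^2\leq c_1^2+(4a-c_1)c_2$. The right side is at most $4ac_1$, and it is also at most $4a^2-2(c_1-a)(2a-c_1)+O(a)$. By \eqref{Squares}, either $c_1=2a+O(\eps a)$ or $c_1=a+O(\eps a)$.

Suppose the latter. Then $\sum c_q=4a-O(\eps a)$ and $\sum c_q(c_1-c_q)=O(\eps a^2)$, so four of the orders equal $a+O(\eps a)$. By the proximity inequality, these four points define a curvilinear scheme. No three are collinear, so a general conic through them is smooth. On this conic, $\wt P$ is a map $\OO_{\PP^1}^{2a}\to\OO_{\PP^1}(4)^a$ whose cokernel has finite length at least $4a-O(\eps a)$. Its image is globally generated, of rank $a$ and degree $O(\eps a)$. So its kernel contains at least $a-O(\eps a)$ independent constant vectors. These give quadratic relations of $G$ that vanish on the length two scheme at infinity of the conic. This contradicts Lemma \ref{Generators}(3).

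Hence $c_p\geq2a-O(\eps a)$ for some point $p\in\Pi$.

\emph{Step 3: smallness.} Write $\wt P=P+P_1+P_0$ in coordinates centered at $p$. Take the line through $p$ with general direction $\theta\in\ell_i$. The argument just used shows that $\wt P$ kills, along this line, at least $a-O(\eps a)$ independent constant vectors. They lie in $\ker P(\theta)=\mathrm{im}\,Q(\theta)$, which has dimension $a$. So $P_1(\theta)Q(\theta)$ and $P_0Q(\theta)$ have rank $O(\eps a)$.

Using four values of $\theta$, we get $uP_1Q\equiv0\pmod{\ell_i}$ for all constant rows $u$ in a subspace of codimension $O(\eps a)$. The linear rows over $S/\ell_i$ that annihilate $Q$ form a graded piece of $\mathrm{Tor}_1^S(G',S/\ell_i)$, of dimension at most $N_i$. Thus $P_1|_{\ell_i}$ is small. The same argument for $zP_0$ shows that $P_0$ is small.

The two values of $i$ give two points $p,p'$. The corresponding matrices $P_1$ differ by $\partial_{p-p'}P$, which therefore has rank $O(\eps a)$ at the point $\ell_{K-1}\cap\ell_K$. If $p\neq p'$, then $2a-O(\eps a)$ relations have all their entries in one hyperplane of $S_2$. At least $a-O(\eps a)$ of them have entries in a fixed $4$-dimensional subspace, contradicting Lemma \ref{Generators}(3). So $p=p'$, and $P_1$ is small.

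Write $\wt Q=Q+Q_1+Q_0$. The cubic part of $\wt P\wt Q=0$ and Lemma \ref{Small} give $P_1=Q_1=0$. The quadratic part, multiplied by $z$, then gives $P_0=Q_0=0$.
\end{proof}

We now pass from cones to curve germs. Insert the entry $1$ in $\Phi$ directly above each $\ell_j$ that is not in the top row. Let $\Phi^*$ be this matrix, possibly with terms of higher order added to entries of nonnegative degree. Its maximal minors define a curve $\Sigma\subseteq\mathrm{Spec}\,\C[[x,y,z]]$ whose tangent cone is the cone over $\Gamma$. Because of the unit entries, $\Sigma$ is a complete intersection.

Divide each entry of an admissible matrix by $z$ to the prescribed degree. The result is a matrix on the blowup, in the coordinates $\xi,\eta,z$; we always complete at the points of $\Gamma$. In this way $\Phi^*$ defines the strict transform $\Sigma_1$, and an admissible deformation of $\Phi^*$ defines deformations $\Sigma_R$ and $\Sigma_{1,R}$.

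Assume that $\Sigma_1$ is reduced, with $\delta(\Sigma_1)\leq\delta_1$. Let $M$ be a torsion-free $\OO_{\Sigma_1}$-module of rank one, and take $W=M/zM$. Choose $e_1,\dots,e_a\in M$, general modulo $z^2M$, and let
$$F=\OO_\Sigma e_1+\dots+\OO_\Sigma e_a\subseteq M.$$
By Lemma \ref{Generators}, $F$ contains $z^2M$, the elements $e_j,xe_j,ye_j,ze_j$ form a basis of $F/z^2M$, and $\mathrm{gr}\,F=G$. By Nakayama's lemma, lifts of the $e_j$ in a deformation $M_R$ of $M$ on $\Sigma_{1,R}$ generate a deformation $F_R$ of $F$. We call the pairs $(\Sigma_R,F_R)$ obtained in this way, and their translates, \textbf{equimultiple}. The translation vector is the \textbf{vertex}.

\begin{thm}\label{Equimultiple}
Every deformation of the pair $(\Sigma,F)$ over a reduced ring $R$ is equimultiple.
\end{thm}

\begin{proof}
\emph{Step 1: a point of the Hilbert scheme.} If $H_\Gamma$ is the Hilbert function of $\Gamma$, then
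$$\delta(\Sigma)=\delta(\Sigma_1)+\sum_{i\geq0}\big(D-H_\Gamma(i)\big)=O\Big(\sum N_j^2+KD\Big)=O(\eps^2a^2).$$
Embed $M$ in the normalization of $\OO_\Sigma$ with colength at most $\delta(\Sigma)$, and multiply by a generator of the conductor. This identifies $F$ with the ideal of a subscheme $Z\subseteq\Sigma$ of length $d\leq2\delta(\Sigma)+4a=O(\eps^2a^2)$.

The choices of $F\subseteq M$ form an irreducible family of dimension $4a^2$: there are $3a^2$ parameters for $A$, and then $a^2$ for an element of $\Hom(A,W/B)$. Since $F$ is general, every component of $\Hilb^d(\AA^3)$ through $Z$ contains this family, and has dimension at least $4a^2$.

Since $\Sigma$ is Gorenstein, $\Ext^1_{\OO_\Sigma}(F,\OO_\Sigma)=0$. Hence the embedding of $F$ extends along every small extension. In particular, a given deformation $F_R$ is the ideal of a deformation $Z_R\subseteq\Sigma_R$.

\emph{Step 2: a normal form.} Since $\mathrm{gr}\,F=G$, the module $F$ has an admissible resolution with leading parts $P,Q$. Deform it, together with $\Phi^*$, to matrices $(\Phi_R,P_R,Q_R)$ resolving the given pair.

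Let $\mathcal U$ be the unipotent group generated by translations and by those automorphisms of the free modules that are lifts of the identity. It acts on the affine space of lifts of $(\Phi,P,Q)$. Choose a graded complement $\mathcal S$ to the tangent space of the orbit of $(\Phi,P,Q)$. The orbit meets $(\Phi,P,Q)+\mathcal S$ only at $(\Phi,P,Q)$: this point is isolated in the intersection, and rescaling contracts the intersection to it.

By the implicit function theorem, after acting by $\mathcal U(R)$ we may assume that the lower order terms of $(\Phi_R,P_R,Q_R)$ lie in $\mathcal S\otimes\mm_R$. Here the higher order terms of the special fiber change the linearization only by a triangular matrix. We claim that the lower order terms now vanish.

\emph{Step 3: rescaling.} Suppose they do not. As $R$ is reduced, we may replace it by a complete discrete valuation ring, with valuation $v$ and uniformizer $\pi$, in which they survive. Let $\nu>0$ be the minimum of $v(c)/j$ over the coefficients $c$ of terms lying $j$ below the prescribed degree. After a finite extension, $\nu$ is an integer.

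Substitute $\pi^\nu(x,y,z)$ for $(x,y,z)$, and divide each entry of prescribed degree $e$ by $\pi^{\nu e}$. We get complexes over the $\pi$-adic completion $R\langle x,y,z\rangle$ of the polynomial ring. Their reductions are lifts $(\wt\Phi,\wt P,\wt Q)$ given by a nonzero element of $\mathcal S$. These reductions are resolutions, so the rescaled modules are free of rank $D$ over $R\langle z\rangle$. After inverting $\pi$, they are base changes of $\OO_{\Sigma_R}$ and $F_R$. These are generically isomorphic, so each linear form has the same characteristic polynomial on both. Thus $\wt\Sigma$ and $\wt G$ have the same support cycle.

\emph{Step 4: a family of lattices.} Work over an algebraic closure of $\mathrm{Frac}\,R$. The Hilbert scheme has dimension at least $4a^2$ at $Z_R$. Fixing the characteristic polynomials of $x,y,z$ imposes $3d$ equations. Modulo these three polynomials, the two equations of $\Sigma_R$ are polynomials, and they impose $2d$ more. So $F_R$ moves in a family of ideals of $\OO_{\Sigma_R}$ of dimension at least $4a^2-5d$, all containing the characteristic polynomial $h(z)$.

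These ideals decompose according to the roots $z_0$ of $h$. If $v(z_0)<\nu$, then rescaling by $z_0$ degenerates $\Sigma_R$ to the cone. Thus the fiber of $\Sigma_R$ over $z_0$ specializes to $\Gamma$, and has length at most $\max(D_0,1)$ at each point. Submodules of colength $l$ in a free module of rank $\rho$ over a power series ring in one variable have at most $\rho l$ parameters. So these roots account for $O(d)$ parameters.

Discard them, and rescale the remaining factor of $h$, which becomes a monic polynomial over $R$. We obtain a family of dimension at least $4a^2-O(d)$ in the Grassmannian of $h^{-1}\mathcal F/h\mathcal F$, where $\mathcal F$ is the rescaled module. It passes through $\mathcal F$. Take its closure over a finite extension of $R$. The special fiber is a family of lattices through $\wt G$ of the same dimension.

By Lemma \ref{Rigidity}, we have $(\wt P,\wt Q)=(P,Q)$ after a translation. By Lemma \ref{Lifts}, $\wt\Sigma$ is then the cone. Therefore $(\wt\Phi,\wt P,\wt Q)$ lies in the $\mathcal U$-orbit of $(\Phi,P,Q)$. This contradicts the choice of $\mathcal S$, and proves the claim.

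\emph{Step 5: conclusion.} The matrices $\Phi_R,P_R,Q_R$ are now admissible. Modulo $(\mm_R,z)$, the matrices $z^{-2}P_R$ and $z^{-2}Q_R$ resolve $W$. So $M_R=\coker(z^{-2}P_R)$ is a deformation of $M$ without $z$-torsion. It is a module on $\Sigma_{1,R}$, and its generators span a quotient of $F_R$. This quotient is flat with special fiber $F$, so it equals $F_R$.
\end{proof}

It remains to encode a singularity. By \cite{LV}, every singularity type of finite type over $\mathbb Z$ occurs on an incidence scheme of distinct points and distinct lines in $\PP^2$, in which any two lines meet at a marked point. Freeing the projective frame, forgetting points on fewer than two lines, and adding general lines only change smooth factors. So we may replace $(X,\mathsf x)$ by $\mathcal A_{\red}$, where $\mathcal A$ is the formal deformation space of an arrangement $L_1,\dots,L_m$ together with its multiple points, and the lines are not all concurrent.

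Let $\nu_p$ be the number of lines through a multiple point $p$. For $e\gg0$, let $\varphi_0$ be the product of $L_1\cdots L_m$ with a general form of degree $e-m$. Let $\varphi_1$ be a general form of degree $e$ with multiplicity $\nu_p$ at each multiple point. Let $\mathcal P$ be the set of base points of this pencil; the new ones are simple. Choose $z$ so that it vanishes nowhere on $\mathcal P$. Put
$$f=L_1\cdots L_m\prod_{i=1}^\kappa(\varphi_1+t_i\varphi_0),\qquad k=\deg f,$$
with general $t_i$. Each $p\in\mathcal P$ is an ordinary singularity of $f$, of multiplicity $K_p\geq\kappa$. We take $\kappa>3|\mathcal P|$, and so large that $K=K_p$ is allowed in Notation \ref{Frames} with $\Gamma_0=\emptyset$ and $\delta_1=0$.

Let $Y$ be the blowup of $\PP^2$ at $\mathcal P$, with total exceptional divisor $E$ and hyperplane class $H$. The strict transform $\Delta$ of $V(f)$ is the disjoint union of the $m$ lines and $\kappa$ smooth fibers $\Delta_i$ of the pencil. Let $\mathcal B$ be the deformation space of $(\mathcal P,f)$ with the multiplicities $K_p$ imposed.

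\begin{lemma}\label{Pencil}
There is a natural smooth morphism $\mathcal B\to\mathcal A$. Every deformation of $f$ in $\mathcal B$ is a product of $m$ lines and $\kappa$ members of a pencil.
\end{lemma}

\begin{proof}
A point of $\mathcal B$ deforms $(Y,\Delta)$, hence each component of $\Delta$. The lines give a point of $\mathcal A$. Since $h^1(\OO_Y)=0$ and $h^0(\OO_Y(\Delta_i))=2$, the deformed fibers belong to one pencil, spanned by deformations of $\varphi_0,\varphi_1$. The pencil has degree zero on each line, so $\varphi_0=s_j\varphi_1$ on $L_j$ for some $s_j\in\mm_R$.

Conversely, an arrangement and a pencil satisfying these equations, with multiplicities $\nu_p$ at the multiple points, give points of $\mathcal B$, because the simple base points deform uniquely. Such data extend along any small extension of the arrangement. Indeed, $\varphi_1$ extends because $e\gg0$, and the $s_j$ are free. On the blowup at the multiple points the lines are disjoint, and the kernel of restriction to them is $\OO((e-m)H)$. It has no $H^1$, so $\varphi_0$ extends too.
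\end{proof}

Forms of degree $k+s$ with multiplicity at least $K_p-1$ at each $p\in\mathcal P$ are the sections of $\OO_Y(\Delta+E+sH)$. For $s\geq0$ they surject onto the sections on $\Delta$, because $H^1(\OO_Y(E+sH))=0$. This bundle has degree $1+s$ on each line. On each fiber it has degree $E\cdot\Delta_i+se$, while $\deg\omega_{\Delta_i}=E\cdot\Delta_i-3e$. So it has no $H^1$, and
\begin{equation}\label{Adjoint}
S_{k+s}\longrightarrow\bigoplus_{p\in\mathcal P}\OO_{\PP^2,p}/\mm_p^{K_p-1}\quad\text{is surjective for }s\geq0.
\end{equation}
Let $f_{k+1}$ be a general form of degree $k+1$ with multiplicities at least $K_p-1$. The vanishing of $H^1$ on $\Delta$ persists after subtracting the points over any one $p$. Thus the term of degree $K_p-1$ of $f_{k+1}$ at that point is general.

The fibers were added to $f$ for the sake of the next lemma, which will keep the points of $\mathcal P$ on the exceptional plane of the blowup of $\AA^3$.

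\begin{lemma}\label{Vertical}
Let $f'\in S_k$. Suppose that at each $p\in\mathcal P$ there are scalars $\zeta_p,\alpha_{pj}$ and a tangent vector $\tau_p$ with
$$f'\equiv\zeta_pf_{k+1}+\partial_{\tau_p}f+\sum_{L_j\ni p}\alpha_{pj}\,f/L_j\pmod{\mm_p^{K_p}},$$
in the coordinates $\xi,\eta$. Then all $\zeta_p$ vanish.
\end{lemma}

\begin{proof}
Fix a fiber $\Delta_i$, and evaluate terms of degree $K_p-1$ at the points of $E\cap\Delta_i$. Let $\mathcal V_s$ be the space of vectors obtained from $H^0(\OO_Y(\Delta+E+sH))$. The forms $f/L_j$ give zero. So the hypothesis says that $\zeta c_i+\mu_i(\tau)\in\mathcal V_0$, where $c_i\in\mathcal V_1$ comes from $f_{k+1}$ and $\mu_i$ is linear.

We claim that $\zeta\mathcal V_1\not\subseteq\mathcal V_0$ if some $\zeta_p\neq0$. Otherwise, $\mathcal V_0$ is stable under multiplication by $\zeta L$ for all $L\in S_1$. Taking $L$ general shows that it is stable under projection to the points over $p$. This projection is nonzero, as the partial derivatives of $f$ show. We get a nonconstant rational function on $\Delta_i$ whose poles are simple and lie over $p$. Since $e\gg0$, adjoint forms of degree $e-3$ give regular differentials with arbitrary values at these points. This contradicts the residue theorem.

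Thus each $(\zeta,\tau)$ with $\zeta\neq0$ imposes at least one condition on each of the independent vectors $c_1,\dots,c_\kappa$. These pairs depend on $3|\mathcal P|<\kappa$ parameters, so none of them occurs for general $f_{k+1}$.
\end{proof}

We now construct a curve with two levels of frames. At $p\in\mathcal P$, use the coordinates $\xi-\xi_p,\eta-\eta_p,z$. Write the lowest term of $f+zf_{k+1}$ as $\prod_{j=1}^{K_p}(\lambda_j+c_jz)$ modulo $z^2$. The $c_j$ are general, so there is a frame with these lines and with empty $\Gamma_0$. Let $\Psi_p$ be its matrix, with the units inserted. The curve of $\Psi_p$ consists of smooth branches with distinct tangents. Its equations are the minors $\psi_0,\psi_1$ omitting columns $0$ and $1$. We use two properties.
\begin{enumerate}
\item[(a)] Modulo $z$, the cofactors of the diagonal entries in $\psi_0$ generate $\mm_p^{K_p-1}$, since their lowest terms are $\prod_{l\neq j}\lambda_l$.
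\item[(b)] The bottom left entry does not occur in $\psi_0$, and its cofactor in $\psi_1$ is a unit.
\end{enumerate}
By (a), we can add higher order terms to the diagonal so that $\psi_0\equiv f+zf_{k+1}\pmod{z^2}$.

Fix $n_0$ larger than the degrees of all the bottom left entries. For $b\gg0$, let $g$ be a general form of degree $b$ with $g\equiv\psi_1|_{z=0}\pmod{\mm_p^{n_0}}$ at every $p$. Then $\Gamma_0=V(f,g)$ is as in Notation \ref{Frames}, and is reduced away from $\mathcal P$. Complete it to a frame $\Gamma$, taking for $\delta_1$ the sum of the $\delta$-invariants of the curves of the $\Psi_p$.

In the matrix $\Phi^*$, replace $f$ and $g$ by power series
$$f+f_{k+1}+f_{k+2}+\cdots,\qquad g+g_{b+1}+\cdots,$$
whose remaining terms are to be determined. On the blowup near $p$, the block containing the $\ell_j$ is invertible. Eliminating it, we find equations $f^\sharp,g^\sharp$ for $\Sigma_1$. They equal $\sum z^sf_{k+s}(\xi,\eta,1)$ and $\sum z^sg_{b+s}(\xi,\eta,1)$, plus corrections that are divisible by $z^2$ and do not involve these two series. The same description holds for admissible deformations.

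\begin{lemma}[Matching]\label{Matching}
We can choose the remaining terms, and add higher order terms to the $\Psi_p$, so that $(f^\sharp,g^\sharp)=(\psi_0,\psi_1)$ at every $p$. Moreover, admissible first order changes of $\Phi^*$ and the $\Psi_p$ that fix $f$ produce every change of $(f^\sharp-\psi_0,g^\sharp-\psi_1)_{p\in\mathcal P}$ whose first components lie in $\mm_p^{K_p}$ modulo $z$.
\end{lemma}

\begin{proof}
We correct the coefficient of $z^s$, for increasing $s$. Consider the first component. For $s\geq1$, use \eqref{Adjoint} to change $f_{k+s}$ so that the errors lie in $\mm_p^{K_p-1}$. Remove them by (a), adding multiples of $z^s$ to the diagonal. For $s=0$, errors in $\mm_p^{K_p}$ are removed by adding elements of $\mm_p$ to the diagonal. In the second component, change $g_{b+s}$ so that the errors lie in $\mm_p^{n_0}$, and remove them by (b). This proves the second statement.

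The same recursion proves the first. The first components already agree modulo $z^2$. The second can be matched modulo $z$ by (b) alone. For $s\geq1$, a change divisible by $z^s$ acts linearly modulo $z^{s+1}$. No leading part is altered.
\end{proof}

Thus $\Sigma_1$ is smooth away from $\mathcal P$, and at $p$ it is the curve of $\Psi_p$. Let $M_p$ be a module as in Theorem \ref{Equimultiple} for that curve, generated by general elements of its normalization. Let $M$ be equal to $M_p$ at $p\in\mathcal P$, and free elsewhere. Finally, let $F\subseteq M$ and $Z\subseteq\Sigma$ be as in Theorem \ref{Equimultiple} and its proof.

A \textbf{standard deformation} of $(\Sigma,F)$ is an equimultiple one in which each pair $(\Sigma_{1,R},M_R)$ at $p\in\mathcal P$ is again equimultiple, with vertex on the exceptional plane $z=0$. We regard the vertices, matrices and generators as part of the data. All equations of $\Sigma_{1,R}$ have order at least $K_p$ along the vertex near $p$. So these vertices and $f_R=f^\sharp_R|_{z=0}$ define a point of $\mathcal B$, hence of $\mathcal A$.

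\begin{lemma}\label{Standard}
\hfill
\begin{enumerate}
\item Every deformation of $(\Sigma,F)$ over a reduced ring is standard, and the resulting point of $\mathcal A$ depends only on the deformation.
\item Along a surjection $R'\to R$, a standard deformation extends over any extension of its point of $\mathcal A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply Theorem \ref{Equimultiple} at the origin, and then at each $p$. We obtain vertices $(p_R,\zeta_p)$ on the blowup, and must show that their $z$-coordinates $\zeta_p$ vanish. Otherwise, pass to an Artinian quotient of $R$ in which the $\zeta_p$ generate a one-dimensional ideal $(\pi)$, and write $\zeta_p=\pi\bar\zeta_p$. Then $f_R+\pi\bar\zeta_pf_{k+1}$ has multiplicity $K_p$ at $p_R$.

Modulo $\pi$ we have a point of $\mathcal B$, so $f_R$ factors as in Lemma \ref{Pencil}. Extend the lines arbitrarily. Extend the pencil with multiplicity $\nu_p$ at the sections $p_R$ of the multiple points, which is possible since $e\gg0$. Its simple base points differ from the corresponding $p_R$ by multiples of $\pi$. Let $f^\circ$ be the product of the extended factors, and write $f_R-f^\circ=\pi f'$. The form $f^\circ$ fails to have multiplicity $K_p$ at $p_R$ only through a displacement of the base point and displacements of the lines. Hence $f'$ satisfies the hypothesis of Lemma \ref{Vertical} with the scalars $-\bar\zeta_p$. So all $\bar\zeta_p$ vanish, a contradiction.

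The first vertex is the locus where $F_R$ is not locally free on $\Sigma_R$. It determines $M_R$, and the other vertices are the corresponding locus for $M_R$. As $R$ is reduced, these sets determine the sections, and the sections determine the lines.

(2) It suffices to treat a small extension of Artinian rings, with kernel $J$. Extend the point of $\mathcal B$ by Lemma \ref{Pencil}. Extend the first vertex, and extend all matrices admissibly, using these points $p_{R'}$ and this form $f_{R'}$.

Over $R$, we have $(f^\sharp,g^\sharp)=(\psi_0,\psi_1)U_p$ for a $2\times2$ matrix $U_p$ that is the identity modulo $\mm_R$. Extend $U_p$ arbitrarily. The error in this equation has coefficients in $J$. Its first component lies in $J\otimes\mm_p^{K_p}$ modulo $z$, because both sides then have multiplicity $K_p$ at $p_{R'}$. Lemma \ref{Matching} removes the error. Finally, extend the generators of the $M_p$, and then those of $F$.
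\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\mathcal H$ be the formal germ of $\Hilb^d(\AA^3)_{\red}$ at $Z$. The ideal of a flat family is flat. So the two equations of a curve containing a deformation of $Z$ extend along any extension of that deformation. In particular, we obtain a deformation of $(\Sigma,F)$ over $\mathcal H$. By Lemma \ref{Standard}(1), it is standard and gives a morphism $\mathcal H\to\mathcal A_{\red}$.

Embed $\mathcal H$ over $\mathcal A_{\red}$ in $\mathcal X=\mathcal A_{\red}\times\widehat\AA^n$. By Lemma \ref{Standard}(2), the standard deformation extends to $\mathcal X$, with the projection as its point of $\mathcal A$. The embedding $F\to\OO_\Sigma$ extends as well, and gives a deformation of $Z$ over $\mathcal X$. Since $\mathcal X$ is reduced, we obtain a morphism $\rho\colon\mathcal X\to\mathcal H$ that is the identity on $\mathcal H$. It remains to show that $\rho$ is smooth.

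Embed $\mathcal X$ over $\mathcal H$ in $\mathcal Y=\mathcal H\times\widehat\AA^{n'}$. Pull back the universal subscheme to $\mathcal Y$, and extend the curve containing it from $\mathcal X$ to $\mathcal Y$. As $\mathcal Y$ is reduced, Lemma \ref{Standard}(1) gives a morphism $\mathcal Y\to\mathcal A_{\red}$ that extends the projection of $\mathcal X$.

Now take a small extension $R'\to R$ and a point $u\in\mathcal X(R)$, with an extension of $\rho(u)$ to $R'$. Then $u$ extends in $\mathcal Y$, so its image extends in $\mathcal A_{\red}$, so $u$ extends in $\mathcal X$. Since $\rho$ has a section, it is surjective on tangent spaces. We can therefore adjust this extension so that it has the prescribed image in $\mathcal H$. Hence $\rho$ is smooth, and $\mathcal A_{\red}\times\widehat\AA^n$ is the product of $\mathcal H$ with a formal affine space.
\end{proof}

\begin{cor}
Fix $(X,\mathsf x)$ as in Theorem \ref{Main}. For all $d\gg0$, its singularity type occurs on the variety of commuting triples of $d\times d$ matrices, and on $\mathrm{Quot}^d(\mathcal E)_{\red}$ for every nonzero vector bundle $\mathcal E$ on a smooth complex threefold.
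\end{cor}

\begin{proof}
Adding disjoint reduced points to $Z$ multiplies the germ by a smooth factor. The Hilbert scheme, the Quot schemes and the scheme of commuting triples are smooth over the corresponding stacks of sheaves of finite length, and $\OO_Z$ lies in each image. The deformations of $\OO_Z$ depend only on formal neighborhoods of its support.
\end{proof}

\begin{remark}
The lengths $d$ produced by the proof are very large, and we make no claim about the nilpotent structure at $Z$. Reducedness of the base enters in Step 3 of Theorem \ref{Equimultiple}, where we test deformations on arcs. It would be interesting to know which non-reduced singularities occur on $\Hilb^d(\AA^3)$ itself.
\end{remark}

\end{document}
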